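# Toricity of rationally connected manifolds with an int-amplified endomorphism, and of smooth toric images

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth rationally connected complex projective variety with an int-amplified endomorphism is toric, answering a question of Fakhruddin. In particular, projective space is the only Fano manifold of Picard number one with an endomorphism of degree greater than one. We also prove the conjecture of Occhetta and Wiśniewski that a smooth projective image of a complete toric variety is toric. Both theorems hold for pairs.

## 1. Introduction

We work over $\mathbb C$. A surjective endomorphism $f$ of a projective variety is *int-amplified* if $f^*H-H$ is ample for some ample $H$. Equivalently, all eigenvalues of $f^*$ on $N^1$ have modulus greater than one [Me, Theorem 1.1]. Polarized endomorphisms are int-amplified.

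**Theorem A.** *Let $X$ be a smooth rationally connected projective variety with an int-amplified endomorphism $f$. Let $D$ be a reduced divisor, possibly zero, with $f^{-1}(D)=D$. Then $X$ has a toric structure for which $D$ is torus-invariant.*

**Corollary B.** *A Fano manifold of Picard number one with a surjective endomorphism of degree greater than one is a projective space.*

**Theorem C.** *Let $g\colon Y\to X$ be a surjective morphism from a complete toric variety to a smooth projective variety. Let $D$ be a reduced divisor on $X$, possibly zero, such that $g^{-1}(D)$ is torus-invariant. Then $X$ has a toric structure for which $D$ is torus-invariant.*

### Previous results

Theorem A answers Fakhruddin's question [Fa, Question 4.4] and its int-amplified form [MZ, Question 1.2]. Toricity was known for surfaces [Na], Fano threefolds [MZZ, To], threefolds of Picard number two [CMZ], and some Fano fourfolds (see [JL]). In arbitrary dimension it was known under extra hypotheses on $f$, for example that $f$ is étale outside a totally invariant divisor [HN, MZ] or that $f$ is Galois [JL]. For $X=\mathbb P^n$, the assertion about $D$ is the divisorial case of the linearity conjecture, which was recently proved in [LM] and [TI].

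Corollary B is a conjecture from the 1980s. Its known cases include:

- homogeneous spaces [PS] and hypersurfaces [Be];
- threefolds [ARV, HM];
- manifolds containing a rational curve with trivial normal bundle [HM];
- fourfolds of index greater than one [KT];
- Galois endomorphisms [JL].

Theorem C with $D=0$ is the Occhetta–Wiśniewski conjecture. It was known for $Y=\mathbb P^n$ [La], for $\rho(X)=1$ [OW], and for surfaces and Fano threefolds [AWZ1, AWZ2]. Kawakami, Sarkar and Witaszek proved the statement for pairs when $\rho(X)=1$ [KSW].

The new results have no restriction on the dimension, the Picard number or the ramification. We do not treat the conjecture of [AWZ1] on Frobenius liftings in positive characteristic.

### Method

In [AWZ1] and [KSW], a lifting of Frobenius is used to transport a 1-form along a family of rational curves. In §2 we obtain such a transport in characteristic zero. It comes from Kawamata–Viehweg vanishing on covers of a ruled surface, combined with the trace of forms, whose use in this subject follows [KT]. In §3 we deduce that an open subset of $X$ is a $\mathbb P^k$-bundle. This already gives Corollary B.

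We then show that the bundle splits off $k+1$ variables from the Cox ring. Its degenerations in codimension one are controlled by a good reduction criterion (§4). The inductive statement is formulated in §5 and proved in §6.

Differential forms are taken over $\mathbb C$ unless stated otherwise. Recall that, for a finite surjective morphism of normal varieties, the trace of a form regular in codimension one is regular in codimension one.

## 2. Minimal rational tangents are linear

**Setting 2.1.** $X$ is a smooth rationally connected projective variety of dimension $n\ge1$, and we are in one of two cases.

- **(End)** $Y=X$, $g=\mathrm{id}$, and $f$ is an int-amplified endomorphism of $Y$.
- **(Tor)** $Y$ is a projective toric variety, $g\colon Y\to X$ is finite and surjective, and $f\colon Y\to Y$ extends the squaring map of the torus.

Put $g_m=g\circ f^m$, a finite morphism. In both cases $f^*H_0-(1+\epsilon)H_0$ is ample for some ample $H_0$ and some $\epsilon>0$. Hence, for every ample $\mathbb Q$-divisor $A$ on $X$ and every Cartier divisor $H$ on $Y$,
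$$g_m^*A-H\ \text{ is ample for } m\gg0. \tag{2.1}$$

Fix a covering family $\mathcal K$ of rational curves of minimal degree on $X$, and let $k+1$ be its anticanonical degree. We regard its members as maps $C=\mathbb P^1\to X$. The following facts, for general $x\in X$, are collected in [Ar, §2].

- The normalized space $\mathcal K_x$ of members through $x$ is smooth and projective of dimension $k-1$. It carries a universal $\mathbb P^1$-bundle with a section contracted to $x$.
- The tangent map $\mathcal K_x\to\mathbb P(T_xX)$ is finite (Kebekus), and it is the normalization of its image $\mathcal C_x$ (Hwang–Mok).
- A general member $C$ of any component has $T_X|_C\cong\mathcal O(2)\oplus\mathcal O(1)^{k-1}\oplus\mathcal O^{n-k}$.

For such a member, let $N_C\subset\Omega_{X,x}$ be the space of values at $x$ of global sections of $\Omega_X|_C$. It has dimension $n-k$ and annihilates the tangent direction of $C$.

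**Proposition 2.2.** *For general $x$, the variety $\mathcal C_x$ is a union of linear subspaces.*

*Proof.* We may assume $k\ge2$. The assertion is constructible, so we may take $x$ very general. Then every $g_m$ is étale over $x$.

Let $C_0,C_1$ be very general members of one component of $\mathcal K_x$. They are very general in $\mathcal K$, and the evaluation map of $\mathcal K$ is smooth along free curves. Thus, for all $m$, each $C_i$ avoids the set $g_m(\operatorname{Sing}Y)$ of codimension at least two, and $C_i\times_{X,g_m}Y$ is smooth.

We will show that $N_{C_0}\subset N_{C_1}$. This suffices, because the corresponding $(k-1)$-dimensional component of $\mathcal C_x$ then lies in the $(k-1)$-plane $\mathbb P(N_{C_0}^\perp)$.

Choose a smooth irreducible projective curve in $\mathcal K_x$ through $[C_0]$ and $[C_1]$. Over it we have a ruled surface $W$ with fibres $C_0,C_1$. The evaluation $\mu\colon W\to X$ has two-dimensional image and contracts a section $E$. Write $E^2=-e<0$. Intersecting with $E$ and $C_0$ shows that
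$$C_0+\tfrac1eE\equiv\mu^*A$$
for some ample $\mathbb Q$-divisor $A$ on $X$. Fix a presentation
$$\mathcal O_Y(-H_2)^{\oplus r_2}\to\mathcal O_Y(-H_1)^{\oplus r_1}\to T_Y\to0 .$$
By (2.1), choose $m$ such that $g_m^*A-H_1$ and $g_m^*A-H_2$ are ample.

The scheme $W\times_{X,g_m}Y$ is smooth and flat over a neighbourhood of $C_0\cup C_1\cup E$, and étale over $E$. Here smoothness means smoothness over $\mathbb C$. Resolve the union of its two-dimensional components without changing it over this neighbourhood. We get a smooth projective surface $W'$, possibly disconnected, with maps $\gamma\colon W'\to W$ and $\mu'\colon W'\to Y$. The divisor $G=\gamma^*(C_0+E)$ is reduced with simple normal crossings. The $\mathbb Q$-divisors
$$\Delta_i=\gamma^*C_0+\tfrac1e\gamma^*E-\mu'^*H_i\equiv\mu'^*(g_m^*A-H_i)$$
are nef and big on each component of $W'$, and $\lceil\Delta_i\rceil=G-\mu'^*H_i$. Kawamata–Viehweg vanishing gives $H^j(W',\mu'^*H_i-G)=0$ for $j=0,1$. So the restrictions
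$$H^0(W',\mu'^*H_i)\to H^0(G,\mu'^*H_i)$$
are bijective. Taking kernels in the dual of the presentation, we find that
$$\operatorname{Hom}(\mu'^*T_Y,\mathcal O_{W'})\to\operatorname{Hom}(\mu'^*T_Y,\mathcal O_G) \tag{2.2}$$
is bijective.

Let $s\in H^0(C_0,\Omega_X|_{C_0})$. Extend $s$ to $C_0\cup E$ by the constant value $s(x)$ on $E$. Pull it back by $dg_m$ to an element of the right side of (2.2), and extend this element to $W'$. Restricting the extension gives a section of $\Omega_Y$ on $C_1\times_XY$, that is, a section of $(g_{m*}\Omega_Y)|_{C_1}$. Its value at each $y\in g_m^{-1}(x)$ is $g_m^*s(x)$.

Now apply the $\mathcal O_X$-linear trace $g_{m*}\Omega_Y\to\Omega_X$. We obtain a section of $\Omega_X|_{C_1}$ with value $(\deg g_m)\,s(x)$ at $x$. Hence $s(x)\in N_{C_1}$. ∎

## 3. A projective bundle on an open subset

By a *$\mathbb P^k$-bundle* we mean a smooth projective morphism whose geometric fibres are $\mathbb P^k$.

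**Proposition 3.1.** *In Setting 2.1 there is a dense open $X^\circ\subset X$ with a $\mathbb P^k$-bundle $\pi\colon X^\circ\to B$, where $k\geq1$. In case (End), some iterate of $f$ maps general fibres onto fibres.*

*Proof.* Since $\mathcal C_x$ is a union of linear spaces, [Ar, Theorem 3.1] applies. It gives a dense open subset $\mathcal V$ of the Stein factorization of the evaluation map of $\mathcal K$, and a $\mathbb P^k$-bundle $\pi\colon\mathcal V\to B$, such that general members of $\mathcal K$ come from lines in fibres.

Let $u\colon\mathcal V\to X$ be the natural quasi-finite map. For general $x$, the points of $u^{-1}(x)$ correspond to the components of $\mathcal K_x$, hence to those of $\mathcal C_x$. So the fibres of $\pi$ through these points have distinct conormal spaces in $\Omega_{X,x}$.

Both $K_{\mathcal V}$ and $u^*K_X$ have degree $-(k+1)$ on a line. Thus the ramification divisor of $u$ misses the general fibre. After shrinking, we assume that $B$ is smooth and affine and that $u$ is étale.

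By a *web* on $Y$ we mean a finite Galois-stable set of $(n-k)$-dimensional subspaces of $\Omega_{\overline{\mathbb C(Y)}}$. Equivalently, it is a generically finite multisection of the Grassmann bundle of $\Omega_Y$. Pulling back the above conormal spaces by $g_m$ gives a web $\mathcal W_m$.

**Step 1: the union $\mathcal W=\bigcup_m\mathcal W_m$ is finite.** The scheme $\mathcal V_m=\mathcal V\times_{X,g_m}Y$ is étale over $Y$ and projective over $B$. Let $P'$ be a connected component of a general fibre of $\mathcal V_m\to B$.

*Case (End).* Here $P'$ is smooth, finite over $\mathbb P^k$, and $K_{P'}=K_Y|_{P'}$. Since $(f^m)^*$ is bijective on $N^1(X)_{\mathbb Q}$, the class $K_{P'}$ is numerically proportional to the pullback of $\mathcal O_{\mathbb P^k}(1)$. By [Yo, Corollary 1.4], a smooth rationally connected projective variety with an int-amplified endomorphism is of Fano type. So $-K_Y\sim_{\mathbb Q}A+\Delta$ with $A$ ample and $\Delta$ effective. As $P'$ is general, it follows that $P'$ is Fano.

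Fano $k$-folds form a bounded family [KMM]. Hence $P'$ contains a very free rational curve $C$ whose anticanonical degree is at most a constant $c(k)$. We may take $C$ not contained in $\Delta$, and then $A\cdot C\le c(k)$.

The deformations of $C$ in $\mathcal V_m$ stay in fibres over $B$. They fill an open subset of a component of $\operatorname{Hom}(\mathbb P^1,Y)$. Along a general such deformation, the conormal bundle of the fibre is the subbundle generated by $H^0(C,\Omega_Y|_C)$. So this component of $\operatorname{Hom}(\mathbb P^1,Y)$ determines the corresponding irreducible component of $\mathcal W_m$. Only finitely many components of $\operatorname{Hom}(\mathbb P^1,Y)$ have $A$-degree at most $c(k)$.

*Case (Tor).* Here $P'$ is normal and projective. Let $M$ be the character lattice, so that $\Omega_Y\subset M\otimes\mathcal O_Y$ on the smooth locus. A cotangent vector of $B$ gives an $M_{\mathbb C}$-valued function on $P'$ that is regular in codimension one, hence constant.

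Thus the conormal space of $P'$ is the space of invariant 1-forms that vanish on $P'$. This space is the kernel of the residue map $M_{\mathbb C}\to\operatorname{Div}(P')_{\mathbb C}$, so it is defined over $\mathbb Q$. By countability, $\mathcal W_0$ consists of constant subspaces of $M_{\mathbb C}$. These are preserved by $f$, so $\mathcal W_m=\mathcal W_0$.

**Step 2: $u$ is an open immersion.** We compare orders of tangency, in the spirit of the discriminantal orders of [HM]; see also [HN].

Let $v$ be a valuation of $\mathbb K=\overline{\mathbb C(X)}$ extending $\operatorname{ord}_D$, for a prime divisor $D$. Let $\Omega_v^{\log}$ be the $\mathcal O_v$-span of $dz_1/z_1,dz_2,\dots,dz_n$, where the $z_i$ are coordinates at a general point of $D=\{z_1=0\}$. The same lattice is obtained from any finite cover of $X$.

Call two distinct subspaces $N,N'\subset\Omega_{\mathbb K}$ a *bad pair at $v$* if $N\cap\Omega_v^{\log}$ and $N'\cap\Omega_v^{\log}$ have the same reduction modulo $\mathfrak m_v$, and this reduction contains a form with nonzero residue. The *contact order* $\tau_v(N,N')\in\mathbb Q_{>0}$ is the largest $c$ such that the two sublattices agree modulo elements of valuation at least $c$.

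The web $\mathcal W$ has bad pairs along only finitely many prime divisors of $Y$. To see this, choose a dense open subset of $Y$ and a finite étale cover of it on which $\mathcal W$ consists of pointwise distinct subbundles. Consider a divisor $\{z_1=0\}$ in this cover. If $N$ contains a logarithmic form with nonzero residue, multiplying that form by $z_1$ shows that the fibre of $N$ contains $dz_1$. So all regular vector fields in $N^\perp$ are logarithmic, and the logarithmic reduction of $N^\perp$ maps onto its ordinary fibre. Distinct members therefore cannot form a bad pair there.

Suppose now that $\mathbb C(\mathcal V)/\mathbb C(X)$ is ramified over a prime divisor $D$. Choose $v$ and an embedding $\mathbb C(\mathcal V)\subset\mathbb K$ exhibiting the ramification. Then $v$ is nontrivial on $\mathbb C(B)$. Otherwise, by properness of $\pi$, it would have a centre on $\mathcal V$, where $u$ is étale.

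So the conormal space $N=\mathbb K\cdot d\,\mathbb C(B)$ contains a form $db/b$ with nonzero residue. Some element $\sigma$ of the inertia group of $v$ changes the embedding of $\mathbb C(\mathcal V)$, and hence $\sigma N\ne N$. Inertia acts trivially on $\Omega_v^{\log}/\mathfrak m_v\Omega_v^{\log}$. Thus $(N,\sigma N)$ is a bad pair. Let $\tau$ be its contact order.

Let $D'$ be a component of $g_m^*D$, with multiplicity $e$. Embed $\mathbb C(Y)$ in $\mathbb K$, compatibly with $g_m$, so that $ev$ extends $\operatorname{ord}_{D'}$. Then $\mathcal W$ has a bad pair along $D'$ with contact order $e\tau$. Since $\mathcal W$ is finite, there are finitely many possibilities for $(D',e)$, independently of $m$. So $(f^m)^*g^*D$ takes only finitely many values. This is impossible, because no eigenvalue of $f^*$ is a root of unity.

Hence $\mathbb C(\mathcal V)/\mathbb C(X)$ is unramified in codimension one. As $X$ is smooth and simply connected, $u$ is birational. Being étale, it is an open immersion.

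**Step 3.** In case (End), Step 1 gives $(f^a)^*\mathcal W_0=(f^b)^*\mathcal W_0$ for some $a>b$. Then $f^{a-b}$ preserves the foliation $\mathcal W_0$, so it maps general fibres onto fibres. ∎

*Proof of Corollary B.* The manifold is rationally connected and the endomorphism is int-amplified. If $\dim B>0$, a divisor on $B$ gives a nonzero effective divisor on $X$ that misses a general fibre. This is impossible when $\rho(X)=1$. So $X=\mathbb P^n$. ∎

## 4. A good reduction criterion

Let $\mathcal O$ be the strict henselization of a normal complex variety of dimension $s+1$ at the generic point of a prime divisor. Let $h$ be a uniformizer, $L$ the fraction field and $\kappa$ the residue field. If $b_1,\dots,b_s\in\mathcal O$ lift a transcendence basis of $\kappa$, then $\kappa=\overline{\mathbb C(b_1,\dots,b_s)}$ and $\mathcal O$ is the henselization of $\kappa[h]_{(h)}$.

Schemes of finite type over $\mathcal O$ come from complex schemes of finite type by pro-étale base change. So resolution of singularities and the usual facts about forms apply to them.

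**Proposition 4.1.** *Let $A\subset L[x_0,\dots,x_k]$ be a finitely generated normal graded $\mathcal O$-subalgebra. Assume that $A_0=\mathcal O$, that $A[1/h]=L[x_0,\dots,x_k]$, and that $A/hA$ is a domain. Suppose there are a finite extension $A\subset A^+$ of normal domains and a finite injective $\mathbb C$-algebra endomorphism $\phi$ of $A^+$ such that:*

1. *$\phi(h)$ is a unit times $h^a$, with $a\ge2$;*
2. *the induced endomorphism of $\operatorname{Spec}A^+[1/h]$ lifts to some projective resolution.*

*Then $A=\operatorname{Sym}_{\mathcal O}A_1$.*

*Proof.* Put $Z=\operatorname{Spec}A$, $Z_0=\operatorname{Spec}A/hA$ and $Z^+=\operatorname{Spec}A^+$. The degree one part of $A/hA$ generates the homogeneous coordinate ring of a nondegenerate variety $V\subset\mathbb P^k_\kappa$. If $V=\mathbb P^k_\kappa$, the conclusion follows from a rank count and Nakayama's lemma.

Suppose instead that $r=\dim V<k$. Then $r\ge1$ and $\deg V\ge2$. Let $\widehat V$ be the affine cone over $V$. The morphism $Z_0\to\widehat V$ is dominant.

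**Step 1: a form of small weight on $Z_0$.** Let $\widetilde V$ be a resolution of $V$ and $H$ the hyperplane class. Then $H^0(\widetilde V,K_{\widetilde V}+rH)\ne0$. Indeed, by Kawamata–Viehweg vanishing this space surjects onto $H^0(C,K_C+H)$ for a general curve section $C$. The latter has dimension at least $\deg V-1$.

A nonzero section gives an $(r+1)$-form over $\kappa$ on the total space of $\mathcal O_{\widetilde V}(-H)$, which is a resolution of $\widehat V$. This form is regular and has weight $r$ for the grading. Its wedge product with $db_1\wedge\dots\wedge db_s$ is a form $\alpha$ over $\mathbb C$, of weight $r$ and top degree $p=r+1+s$.

For a smooth $\kappa$-variety $W$ mapping to $\widehat V$, let $\alpha_W$ be the pullback of $\alpha$ if $W$ dominates $\widehat V$, and zero otherwise. These forms are regular and compatible with restriction to smooth subvarieties. To check this, lift the maps to the resolution of $\widehat V$ after proper surjective base changes. Then use the fact that a form of top degree vanishes on every proper subvariety. In particular, we have a nonzero form $\alpha_0$ on the smooth locus of $Z_0$.

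**Step 2: a pullback of $\alpha_0$ extends off the special fibre.** Extend the resolution in (2) to a projective resolution $\widetilde Z\to Z^+$ on which $E=\{h=0\}_{\rm red}$ has simple normal crossings. Let
$$\mathcal I=\Omega^p_{\widetilde Z}(\log E)(-E).$$
This is the sheaf of $p$-forms that restrict to zero on every component $E_i$. The forms $\alpha_{E_i}$ agree on intersections, so they define a section $\alpha_E$ of $\Omega^p_{\widetilde Z}/\mathcal I$. The obstruction to lifting it is $\partial\alpha_E\in H^1(\widetilde Z,\mathcal I)$. This group is a finite $A^+$-module, so its $h$-power torsion is killed by some $h^c$.

Given $m$, choose a projective birational morphism $\rho\colon\widetilde Z_1\to\widetilde Z$, an isomorphism outside $E$, such that $\phi^m$ induces a morphism $\psi\colon\widetilde Z_1\to\widetilde Z$. We may assume that $\widetilde Z_1$ is regular and that $E_1=\rho^{-1}(E)_{\rm red}$ has simple normal crossings. Define $\mathcal I_1$ like $\mathcal I$.

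For such a modification, $R\rho_*\Omega^j(\log E_1)=\Omega^j(\log E)$ for all $j$ [MP, Theorem 31.1]. By duality, $R\rho_*\mathcal I_1\cong\mathcal I$. So the same $h^c$ kills the $h$-power torsion of $H^1(\widetilde Z_1,\mathcal I_1)$, for every $m$.

Fix $c'$ with $\operatorname{div}(h)\le c'E$ on $\widetilde Z$, and take $m$ with $a^m\ge c'(c+1)$. Then $\psi^*E\ge(c+1)\operatorname{div}(h)$, so pullback by $\psi$ maps $\mathcal I$ into $h^c\mathcal I_1$. Therefore
$$\partial(\psi^*\alpha_E)=\psi^*\partial\alpha_E=h^c\xi$$
for some $\xi\in H^1(\widetilde Z_1,\mathcal I_1)$. The left side is killed by $h$, since $h$ kills $\Omega^p/\mathcal I_1$. So $\xi$ is $h$-power torsion, and $h^c\xi=0$. Thus $\psi^*\alpha_E$ lifts to a regular $p$-form $\eta_1$ on $\widetilde Z_1$.

**Step 3: taking the trace.** Let $\gamma\colon Z^+\to Z$ correspond to $A\subset A^+\xrightarrow{\phi^m}A^+$. The form $\eta=\operatorname{Tr}_\gamma(\eta_1)/\deg\gamma$ is regular in codimension one on $Z$. We claim that it restricts to $\alpha_0$.

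Choose a form $\alpha'$, regular at the generic point of $Z_0$, that restricts to $\alpha_0$. Then $\eta_1-\gamma^*\alpha'$ restricts to zero on each component of $\gamma^{-1}(Z_0)$. A local basis of $\Omega^p_Z(\log Z_0)$ pulls back to a logarithmic basis at the generic points of these components. In this basis, the coefficients of $\eta_1-\gamma^*\alpha'$ vanish on all the components. Their traces therefore vanish on $Z_0$. This proves the claim.

**Step 4: the contradiction.** Replace $\eta$ by its component of weight $r$. It still restricts to $\alpha_0\neq0$. Since $h$ is a uniformizer along $Z_0$, we have $dh\wedge\eta\ne0$.

But $dh\wedge\eta$ is a regular $(r+s+2)$-form on $\mathbb A^{k+1}_L$, and $\dim_L\Omega_{L/\mathbb C}=s+1$. Each of its terms involves at least $r+1$ of the $dx_i$, so it has weight at least $r+1$. This is a contradiction. ∎

**Remark 4.2.** Conditions (1) and (2) can be met whenever $A^+$ is *toric*, by which we mean
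$$A^+=\bigoplus_{m\in\Gamma}t^{\lceil\ell(m)\rceil}\mathcal O^+\chi^m .$$
Here $\mathcal O^+$ is a discrete valuation ring finite over $\mathcal O$ with uniformizer $t$, $\Gamma$ is a normal affine semigroup, and $\ell$ is a maximum of finitely many rational linear forms. Such a ring is normal and finitely generated. Let $\phi$ fix a coefficient field and square $t$ and every $\chi^m$. This map lifts to a toric resolution of the generic fibre.

## 5. Graded rings

Let $\Lambda$ be a lattice and $R=\bigoplus_{\lambda\in\Lambda}R_\lambda$ a finitely generated graded $\mathbb C$-domain. The torus $T=\operatorname{Hom}(\Lambda,\mathbb C^*)$ acts on $Z=\operatorname{Spec}R$. For $\theta\in\Lambda$, let $Z^{ss}(\theta)$ be the locus where some element of some $R_{j\theta}$ with $j>0$ does not vanish.

We call $R$ *admissible* if it satisfies the following three conditions.

- **(R1)** Some linear form $\Lambda\to\mathbb Z$ makes $R$ nonnegatively graded with degree zero part $\mathbb C$.
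- **(R2)** $R$ is factorial, and $\operatorname{Frac}R$ has no nontrivial finite extension unramified at all height one primes of $R$.
- **(R3)** For some $\theta$, the set $Z^{ss}(\theta)$ is nonempty and smooth, $T$ acts freely on it, and the smooth projective variety $X=Z^{ss}(\theta)/T$ is rationally connected.

We also require one of the following.

- **(End)** $R$ has rational singularities and a finite injective $\mathbb C$-algebra endomorphism $\phi$ with $\phi(R_\lambda)\subset R_{\Phi\lambda}$, where all eigenvalues of $\Phi\in\operatorname{End}\Lambda$ have modulus greater than one.
- **(Tor)** There is a finite $\Lambda$-graded extension $R\subset R^+=\mathbb C[\Gamma]$, where $\Gamma$ is a normal affine semigroup and the monomials are homogeneous.

The unstable locus may contain divisors. This freedom is needed in the induction.

**Theorem 5.1.** *An admissible ring is a polynomial ring on homogeneous generators.*

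*Proof of Theorems A and C, assuming Theorem 5.1.* In Theorem C, replace $Y$ by the Stein factorization of $g$. This is a projective toric variety onto which $Y$ maps equivariantly. So we may assume that $g$ is finite.

In both theorems $X$ is rationally connected. Hence it is simply connected and $\Lambda=\operatorname{Pic}X=H^2(X,\mathbb Z)$ is a lattice. Let $R=\bigoplus_\lambda H^0(X,\mathcal L_\lambda)$ be the Cox ring.

For Theorem A, $X$ is of Fano type [Yo]. So $R$ is finitely generated [BCHM] and has log terminal, hence rational, singularities [GOST]. Take $\phi=f^*$. A section of $f^*\mathcal L_\lambda$ is integral over $\phi(R)$, by its characteristic polynomial. Every homogeneous element has a power of this kind, so $\phi$ is finite.

For Theorem C, take $R^+=\bigoplus_\lambda H^0(Y,g^*\mathcal L_\lambda)$. This is a normal affine semigroup ring, integral over $R$ for the same reason. By the Artin–Tate lemma, $R$ is finitely generated.

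Degree on a general complete intersection curve gives (R1). The Cox ring is factorial. For ample $\theta$, the set $Z^{ss}(\theta)$ is the universal torsor, and its complement has codimension at least two [ADHL]. The torsor is simply connected, because $\pi_2(X)=H_2(X,\mathbb Z)\to\pi_1(T)$ is onto. This gives (R3) and, by purity, (R2). So $R$ is a polynomial ring.

Let $s_1,\dots,s_r\in R$ be the prime elements defining the components of $D$. In case (End), after iterating, $\phi(s_i)=c_is_i^{a_i}$ with $c_i\in\mathbb C^*$. Here $a_i\ge2$, since $a_i$ is an eigenvalue of $\Phi$. In case (Tor), each $s_i$ is a scalar multiple of a monomial.

We claim that if $s$ is a homogeneous prime of this kind in an admissible ring $R$, then
$$R'=R[u,v]/(uv-s)$$
is admissible. Grade it by $\Lambda\oplus\mathbb Z$, with $\deg u=(0,1)$ and $\deg v=(\deg s,-1)$.

- For (R1), double the given linear form and give $u$ weight one.
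- For (R2), $u$ is prime and $R'[1/u]=R[u^{\pm1}]$, so $R'$ is factorial. An extension unramified over $R[u^{\pm1}]$ is generated by a root of $u$, and it is ramified along $u=0$ unless it is trivial.
- For (R3), the semistable locus of $(\theta,1)$ is $Z^{ss}(\theta)\times\mathbb C^*$.
- In case (Tor), use the normalization of $R^+[u,s/u]$.
- In case (End), put $\phi(u)=u^a$ and $\phi(v)=cv^a$. Pull back a log resolution of $(Z,\{s=0\})$ along the flat map $\operatorname{Spec}R'\to Z$. The result has toric singularities $uv=\text{monomial}$. Flat base change then shows that $R'$ has rational singularities.

This proves the claim. The other $s_j$ remain prime in $R'$, so we can repeat the construction. By Theorem 5.1, the ring $R[u_i,v_i]_{i\le r}/(u_iv_i-s_i)$ is regular. Hence $ds_1,\dots,ds_r$ are linearly independent at the origin of $Z$.

So the $s_i$ belong to a homogeneous coordinate system on $Z$. Its diagonal torus acts on $X$ with a dense orbit and preserves $D$. ∎

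## 6. Proof of Theorem 5.1

We use induction on $\dim X$. If $X$ is a point, then $Z$ is a factorial affine toric variety with a fixed point, hence an affine space. Assume $\dim X>0$.

### 6.1. The fibration of $Z$

Let $\mathcal L_\lambda$ be the line bundles on $X$ associated with the torsor $Z^{ss}(\theta)\to X$. Then $R_\lambda\subset H^0(X,\mathcal L_\lambda)$ and $\mathcal L_\theta$ is ample. The map $\Lambda\to\operatorname{Pic}X$ is onto because $R$ is factorial.

We first check that $X$ is as in Setting 2.1. In case (Tor), take $Y=\operatorname{Proj}\bigoplus_jR^+_{j\theta}$.

In case (End), finiteness of $\phi$ shows that the preimage of $Z^{ss}(\lambda)$ under $\operatorname{Spec}\phi$ is $Z^{ss}(\Phi\lambda)$. There are finitely many semistable loci, and taking preimages under a surjection is injective. So we may replace $\phi$ by an iterate under which $Z^{ss}(\theta)$ is its own preimage. This induces a surjective endomorphism $f$ of $X$ with $f^*\mathcal L_\lambda=\mathcal L_{\Phi\lambda}$. It is int-amplified by the eigenvalue criterion.

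Let $\pi\colon X^\circ\to B$ be given by Proposition 3.1. Let $\beta(\lambda)$ be the degree of $\mathcal L_\lambda$ on a line in a fibre. Write $\Lambda'=\ker\beta$ and $\beta(\Lambda)=d\mathbb Z$ with $d>0$. The form $\beta$ gives a nonnegative grading of $R$. Let $S$ be its degree zero part, and put $K=\operatorname{Frac}S$ and $K_0=\mathbb C(B)$.

Shrink $B$ so that it is affine and $\mathcal L_\lambda|_{X^\circ}$ is trivial for $\lambda\in\Lambda'$. Let $Z^\circ\subset Z$ be the preimage of $X^\circ$. Let $h_0$ be a homogeneous equation for the divisorial part of $Z\setminus Z^\circ$. It does not vanish on the fibres of $\pi$, so $h_0\in S$. Then
$$R[1/h_0]=\bigoplus_{\lambda}H^0(X^\circ,\mathcal L_\lambda),\qquad S[1/h_0]\cong\mathcal O(B)[\Lambda']. \tag{6.1}$$
So $\operatorname{Spec}R[1/h_0]$ is a relative cone over $\operatorname{Spec}S[1/h_0]$, and $Z^\circ$ is the complement of its vertex section.

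Let $P_0$ be the generic fibre of $\pi$, a Severi–Brauer variety over $K_0$. Let $\mathcal P=\operatorname{Proj}R$, for the $\beta$-grading. Its generic fibre over $S$ is $P=P_0\otimes_{K_0}K$, and
$$R\otimes_SK=\bigoplus_{j\geq0}H^0(P,\mathcal O(dj)). \tag{6.2}$$

The ring $S$ is a quotient of $R$, so it is finitely generated and satisfies (R1). Every factor in $R$ of a nonzero element of $S$ lies in $S$. Thus $S$ is factorial and its primes remain prime in $R$. The valuation of any other prime of $R$ is trivial on $K$. Since $K$ is algebraically closed in $\operatorname{Frac}R$, it follows that $S$ satisfies (R2).

Our goal is to prove that $R=S[x_0,\dots,x_k]$.

In case (End), iterate $\phi$ so that $f$ maps general fibres to fibres. Then $\beta\circ\Phi=q\beta$ for an integer $q>1$. Iterating again, we assume $q>k$. Let $R^+$ denote $R$, viewed as an extension of $R$ through $\phi$.

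In both cases, define $S^+,K^+,\mathcal P^+,P^+$ from $R^+$ in the same way. Then $S\subset S^+$ and $\mathcal P^+\to\mathcal P$ are finite. Fix an embedding of $K^+$ in $\overline K$. The map $P^+_{\overline K}\to P_{\overline K}$ is the base change of a finite morphism
$$F\colon Y_0\otimes_{\mathbb C}\overline{K_0}\to P_0\otimes_{K_0}\overline{K_0},$$
where $Y_0$ is a complex variety, as follows.

In case (End), $Y_0=\mathbb P^k$, and $F$ is induced by $f$. It is given by forms of degree $q$.

In case (Tor), $S^+=\mathbb C[\Gamma_0]$ for a face $\Gamma_0$ of $\Gamma$. The variety $Y_0$ is the projective toric variety defined by the image of $\Gamma$ in $\mathbb Z\Gamma/\mathbb Z\Gamma_0$. Its torus action extends to $\mathcal P^+$ over $S^+$. Since $\mathbb Z\Gamma_0\to\Lambda'$ is onto, we can choose the torus coordinates of $Y_0$ to be monomials of $\Lambda$-degree zero. Passing to $T$-invariant rational functions then gives $F$.

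### 6.2. Fibres in codimension one

A *place* will mean a valuation $w$ of $\overline K$ extending $\operatorname{ord}_h$ for a prime $h$ of $S$. We will use the following fact:
$$\text{if } c\in\overline{K_0}\text{ and } w(c)\ge0\text{ for all places } w,\text{ then } c\in\mathbb C. \tag{6.3}$$
Indeed, the minimal polynomial of $c$ over $K$ has coefficients in $K_0\cap S=\mathbb C$.

For a place $w$, let $L$ be its inertia field over $K$. Then $\mathcal O=\mathcal O_w\cap L$ is a strict henselization of $S_{(h)}$. Define $L^+=LK^+$ and $\mathcal O^+$ similarly. Since $\operatorname{Br}L=0$, we have $P_L\cong\mathbb P^k_L$.

The scheme $\mathcal P_{\mathcal O}$ is normal. Its special fibre is reduced because $R/hR$ is a domain, but a priori it may be reducible. Let $\mathcal N_w$ be the set of valuations of $L(P)$ given by the components of this fibre. Each is integer-valued and takes the value $1$ on $h$.

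The map $\mathcal P^+_{\mathcal O^+}\to\mathcal P_{\mathcal O}$ is a finite surjection of normal schemes. So the extensions to $L^+(P^+)$ of the members of $\mathcal N_w$ correspond to the components of the special fibre of $\mathcal P^+_{\mathcal O^+}$.

A valuation of $L(P)$ is *Gauss* if it is the order of vanishing along the special fibre of $\operatorname{Proj}\operatorname{Sym}\mathcal M$, for a lattice $\mathcal M\subset H^0(P_L,\mathcal O(1))$. The valuation determines $\mathcal M$ up to a scalar.

**Lemma 6.1.** *Every $\nu\in\mathcal N_w$ is Gauss. In case (End), after replacing $\phi$ by an iterate, every $\nu$ has a unique extension to $L^+(P^+)$, and this extension is Gauss up to normalization.*

*Proof.* Choose coordinates $x_0,\dots,x_k$ on $P_L$ and put
$$A(\nu)=\bigoplus_j\{s\in L[x]_j:\nu(s/x_0^j)\ge0\}.$$
This ring is normal and $A(\nu)/hA(\nu)$ is a domain. We must show that it is the symmetric algebra of its degree one part.

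The integral closure of $A(\nu)$ in $\bigoplus_jH^0(P^+_{L^+},F^*\mathcal O(j))$ is
$$A^+(\nu)=\bigoplus_j\{s:\nu^+(s/x_0^j)\ge0\text{ for all extensions }\nu^+\text{ of }\nu\}.$$
If $A^+(\nu)$ is toric in the sense of Remark 4.2, then $A(\nu)$ is finitely generated by Artin–Tate, and Proposition 4.1 shows that $\nu$ is Gauss.

*Case (Tor).* The torus preserves each component of the special fibre of $\mathcal P^+_{\mathcal O^+}$. So every $\nu^+$ is torus-invariant, hence monomial. Also $F^*\mathcal O(1)$ is isomorphic to a toric line bundle. Replacing $x_0$ by a monomial section changes $\nu^+(s/x_0^j)$ only by a constant times $j$. So $A^+(\nu)$ is toric.

*Case (End).* Let $\Sigma$ be the set of primes of $S$, up to scalars, for which $\mathcal N_w$ is not a single Gauss valuation. They divide $h_0$, so they are homogeneous and finite in number.

Suppose the prime of $S^+=S$ below $w$ is not in $\Sigma$. Then $\mathcal N_w$ has one element $\nu$, with one extension, and that extension is Gauss. So $A^+(\nu)$ is toric, and $h\notin\Sigma$.

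Thus every prime lying over a member of $\Sigma$ through $\phi$ belongs to $\Sigma$. Since $\Sigma$ is finite, each member has exactly one prime over it, and this correspondence is a permutation of $\Sigma$. After iterating, $\phi(h)\in\mathbb C^*h^a$ for each $h\in\Sigma$. The exponent $a$ is an eigenvalue of $\Phi$, so $a\ge2$. If $h\notin\Sigma$, then no prime over $h$ is in $\Sigma$, and the lemma holds for $h$.

Let $h\in\Sigma$. Both $\mathcal O$ and $\mathcal O^+$ are strict henselizations of $S_{(h)}$. Identifying them, we get a finite surjective endomorphism of the scheme $\mathcal P_{\mathcal O}$. It permutes the components of the special fibre. This proves uniqueness of extensions, and it remains to show that each $\nu\in\mathcal N_w$ is Gauss.

Some power of this endomorphism fixes the component of $\nu$. That power is given by a semilinear endomorphism $\psi$ of $L[x]$, sending the $x_i$ to forms of some degree $q'$. Rescale these forms by an element of $L^*$ so that $\nu(\psi(x_0)/x_0^{q'})=0$. Then $A(\nu)$ is the integral closure of $\psi(A(\nu))$ in $L[x]$. So Proposition 4.1 applies with $A=A^+=A(\nu)$, provided that $A(\nu)$ is finitely generated.

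The variety $Z$ is factorial with rational singularities, so it is Gorenstein and canonical. On a klt variety, the algebra $\bigoplus_{i\ge0}\mathcal O(iD')$ is finitely generated for every Weil divisor $D'$, by [BCHM] applied to a small $\mathbb Q$-factorialization. By passing to an étale neighbourhood, the same holds on $Z_{\mathcal O}=\operatorname{Spec}(R\otimes_S\mathcal O)$.

Let $D'$ be the union of the components of $\{h=0\}\subset Z_{\mathcal O}$ other than the one corresponding to $\nu$. The ring of functions on $Z_{\mathcal O}\setminus D'$ is a quotient of the above algebra, so it is finitely generated. By (6.2), it is isomorphic to the $d$-th Veronese subring of $A(\nu)$, after rescaling the graded pieces by powers of $h$. Hence $A(\nu)$ is finitely generated. ∎

Put $\mathbb V=H^0(P_0\otimes\overline{K_0},\mathcal O(1))$. By Lemma 6.1, each pair $(w,\nu)$ defines an $\mathcal O_w$-lattice $\mathcal M_{w,\nu}\subset\mathbb V\otimes\overline K$, up to a scalar. A lattice is *diagonal* in a basis if it is spanned by multiples of the basis vectors.

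### 6.3. Simultaneous diagonalization

**Lemma 6.2.** *There is a $\overline{K_0}$-basis of $\mathbb V$ in which every $\mathcal M_{w,\nu}$ is diagonal.*

*Proof in case (End).* The use of invariant theory here follows the treatment of projective bundles in [Am, AK].

Let $U$ be the complex variety of endomorphisms of $\mathbb P^k$ given by forms of degree $q$. It is affine, being the complement of the resultant hypersurface. The group $G=\mathrm{PGL}_{k+1}^2$ acts on it by $(g_1,g_2)F=g_2Fg_1^{-1}$. Choose a basis of $\mathbb V$, so that $F\in U(\overline{K_0})$.

Fix $(w,\nu)$. By Lemma 6.1, $A(\nu)\subset A^+(\nu)$ is a finite map from a polynomial ring over $\mathcal O$ to the $q$-th Veronese of a polynomial ring over $\mathcal O^+$. So there is $g=(g_1,g_2)\in G(\overline K)$ such that
$$gF\in U(\mathcal O_w),\quad\text{and } g_2\text{ carries }\mathcal M_{w,\nu}\text{ to the standard lattice}. \tag{6.4}$$
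By (6.3), every $G$-invariant function on $U$ takes a complex value at $F$. Hence $F$ lies in the reduced fibre $Q$ of $U\to U/\!/G$ over a complex point.

Let $F_0\in Q(\mathbb C)$ have closed orbit, with stabilizer $H$. By the theorems of Matsushima and Luna [Lu, III.1], $H$ is reductive and there is a $G$-equivariant morphism $\rho\colon Q\to G/H$.

We claim that $H^0$ is a torus. Otherwise $H$ contains a nontrivial unipotent one-parameter subgroup. It lifts to unipotent matrices with
$$u_2(t)F_0(x)=F_0(u_1(t)x).$$
The left side has degree at most $k$ in $t$. If $u_1(t)x$ has degree $e$, then the right side has degree $qe$, because the components of $F_0$ have no common zero. Since $q>k$, we get $u_1=1$ and then $u_2=1$. This proves the claim. We choose $F_0$ so that $H^0$ is diagonal.

Change coordinates over $\overline{K_0}$ so that $\rho(F)$ is the identity coset. For $g$ as in (6.4), we have $gH=\rho(gF)\in(G/H)(\mathcal O_w)$. The ring $\mathcal O_w$ is strictly henselian and $G\to G/H$ is smooth. Hence
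$$g\in G(\mathcal O_w)H(\overline K)=G(\mathcal O_w)H^0(\overline K).$$
So $\mathcal M_{w,\nu}$ is diagonal.

*Proof in case (Tor).* Let $\chi=(\chi_0,\dots,\chi_N)^{\mathsf T}$ be the monomial basis of the sections of $F^*\mathcal O(1)$. A basis $y$ of $\mathbb V$ pulls back to $c\chi$, where $c$ is a $(k+1)\times(N+1)$ matrix over $\overline{K_0}$.

Let $\mathrm{Ch}$ be the Chow form of $\chi(Y_0)\subset\mathbb P^N$. It vanishes on a matrix exactly when its rows have a common zero on $\chi(Y_0)$. Thus $\mathrm{Ch}(c)\ne0$. Write
$$\mathrm{Ch}=\sum_\mu a_\mu\,\mu,\qquad a_\mu\in\mathbb C^*,$$
where the $\mu$ are linearly independent monomials of the same positive degree in the maximal minors.

Fix $(w,\nu)$. Since $A^+(\nu)$ is toric, its degree one part has a basis $e=\delta^{-1}\chi$ with $\delta$ diagonal. Let $x=gy$ be a basis of $A(\nu)_1$. Then $x=c'e$, where $c'=gc\delta$ has entries in $\mathcal O_w$.

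Scale the Chow form of $e(Y_0)$ so that it is integral with nonzero reduction. It has the form
$$\mathrm{Ch}'=\sum_\mu a_\mu\gamma_\mu\,\mu .$$
Linear independence of the $\mu$ gives $\gamma_\mu\in\mathcal O_w$. The reduction of $\mathrm{Ch}'$ is the Chow form of the specialization of $e(Y_0)$. The $e_i$ are integral over $\mathcal O[x]$, so the $x_j$ have no common zero on this specialization. Hence $\mathrm{Ch}'(c')$ is a unit, and
$$\frac{\mu(c)}{\mathrm{Ch}(c)}=\frac{\gamma_\mu\,\mu(c')}{\mathrm{Ch}'(c')}\in\mathcal O_w .$$

By (6.3), the left side is a complex number. Fix $\mu$ for which it is nonzero, and a minor $\det c_I$ occurring in $\mu$. Then $\det c'_I$ is a unit for every $(w,\nu)$. Change $y$ so that $c_I$ is the identity matrix. Now $x=c'_I\,\delta_I^{-1}y$ with $c'_I\in \mathrm{GL}_{k+1}(\mathcal O_w)$. So $\mathcal M_{w,\nu}$ is spanned by $\delta_I^{-1}y$ and is diagonal. ∎

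### 6.4. Descent

**Lemma 6.3.** *There is an isomorphism $P_0\cong\mathbb P^k_{K_0}$ in whose coordinates every $\mathcal M_{w,\nu}$ is diagonal.*

*Proof.* Let $\mathfrak A$ be the central simple $K_0$-algebra attached to $P_0$, so that $\mathfrak A\otimes\overline{K_0}=\operatorname{End}\mathbb V$. Let $K_1/K_0$ be a finite Galois extension over which the coordinates of Lemma 6.2 are defined. Its group $\Pi$ is also the Galois group of $K_1K/K$. Put
$$\mathcal E=\{a\in\mathfrak A\otimes_{K_0}K_1: a\mathcal M_{w,\nu}\subset\mathcal M_{w,\nu}\text{ for all }(w,\nu)\}.$$
This is a $\Pi$-stable $\mathbb C$-algebra. It contains the $k+1$ coordinate idempotents.

The algebra $\mathcal E$ is finite-dimensional. Indeed, the coordinates spread out over a finite cover of an open subset of $B$. So the lattices are standard away from finitely many homogeneous primes of $S$. Over each of those primes there are finitely many lattices, up to conjugacy over $K_1K$. Hence there is a homogeneous $h_1\in S\setminus\{0\}$ such that $h_1a_{ij}$ is integral over $S$ for all matrix entries $a_{ij}$ of all $a\in\mathcal E$. These elements lie in a single graded piece of the integral closure of $S$ in $K_1[\Lambda']$. That piece is finite-dimensional by (R1).

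By [Ta], the radical of $\mathcal E$ has a $\Pi$-stable semisimple complement $\mathcal E_0$. By Malcev's theorem, every semisimple subalgebra of $\mathcal E$ is conjugate into $\mathcal E_0$. So $\mathcal E_0$ contains $k+1$ nonzero orthogonal idempotents.

For any $(w,\nu)$, the reduction map
$$\mathcal E_0\to\operatorname{End}(\mathcal M_{w,\nu}/\mathfrak m_w\mathcal M_{w,\nu})$$
is injective. Its kernel is generated by an idempotent, and a nonzero idempotent has nonzero reduction.

The order $\operatorname{End}\mathcal M_{w,\nu}$ is defined over $\mathcal O$. So the inertia group $\operatorname{Gal}(\overline K/L)$ acts trivially on its reduction, and hence on $\mathcal E_0$. By (R2) for $S$, the images of the inertia groups generate $\Pi$. Therefore $\mathcal E_0\subset\mathfrak A$.

So the algebra $\mathfrak A$, of degree $k+1$, contains $k+1$ nonzero orthogonal idempotents that preserve all the lattices. It is therefore split, and these idempotents give the required coordinates. ∎

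### 6.5. The induction step

By Lemma 6.3 and (6.2), $R\otimes_SK$ is the $d$-th Veronese subring of $K[x_0,\dots,x_k]$. It is factorial and $k\ge1$, so $d=1$. Multiply each $x_i$ by an element of $K^*$ so that it lies in $R$ and is divisible by no prime of $S$.

Let $h$ be a prime of $S$, $w$ a place above it, and $\nu\in\mathcal N_w$. On $K(P)$, the valuation $\nu$ agrees with the valuation $\operatorname{ord}_h$ of $R$. Hence $\nu(x_i/x_0)=0$ for all $i$. The lattice of $\nu$ is diagonal, so up to a scalar it is spanned by the $x_i$. Thus, for every form with coefficients in $K$,
$$\operatorname{ord}_h\Big(\sum c_\alpha x^\alpha\Big)=\min_\alpha\operatorname{ord}_h(c_\alpha).$$
This holds for all $h$, so every element of $R$ has its coefficients in $S$. Therefore
$$R=S[x_0,\dots,x_k].$$
The part of $R$ of $\beta$-degree one is a free $\Lambda$-graded $S$-module. By the graded Nakayama lemma, we may replace the $x_i$ by a $\Lambda$-homogeneous basis.

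It remains to show that $S$, graded by $\Lambda'$, is admissible. We have checked (R1) and (R2). Condition (End) is inherited through $\phi|_S$, and $S$ has rational singularities because $S[x]$ does. Condition (Tor) is inherited through $S\subset S^+$.

For (R3), put $\lambda_0=\deg x_0$. Then $\Lambda=\Lambda'\oplus\mathbb Z\lambda_0$. Write $\theta=\theta'+\beta(\theta)\lambda_0$, where $\beta(\theta)>0$. A point $b\in\operatorname{Spec}S$ is $\theta'$-semistable if and only if $(b,1,0,\dots,0)\in Z$ is $\theta$-semistable. The two points have isomorphic stabilizers, and one is a smooth point if and only if the other is.

So the $\theta'$-semistable locus is smooth and the action on it is free. By (6.1), it contains $\{h_0\ne0\}$. Its quotient has function field $\mathbb C(B)$, so it is rationally connected of dimension $\dim X-k$.

By induction, $S$ is a polynomial ring on homogeneous generators. Hence so is $R$. This proves Theorem 5.1, and with it Theorems A and C. ∎
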